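\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\vv}{\mathfrak v}
\newcommand{\PO}{\mathfrak{PO}}
\newcommand{\CA}{\mathcal A}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Fixed points on compact toric manifolds]{Fixed points of Hamiltonian diffeomorphisms on compact toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
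Arnold conjectured that a Hamiltonian diffeomorphism of a closed symplectic manifold has at least as many fixed points as a function must have critical points. We decide this question for Fano toric manifolds: it fails for every one of them other than $\C P^n$, and for every toric K\"ahler form. In particular it fails for $S^2\times S^2$. In each dimension $2n\ge4$ we construct a smooth Hamiltonian diffeomorphism with exactly one fixed point. For three families of toric manifolds we determine the least number of fixed points. The lower bounds are read off from the valuations of the critical points of the potential function of Fukaya--Oh--Ohta--Ono. The upper bounds come from a theorem which fuses fixed points whose actions differ by periods.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$. We write $\ff(X)$ for the least number of fixed points of a smooth Hamiltonian diffeomorphism of $X$, degenerate fixed points being allowed. Arnold \cite{Ar} conjectured that $\ff(X)$ is at least the least number of critical points of a function on $X$. Since $[\omega]^n\ne0$, this would imply
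\begin{equation}\label{eq:arnold}
\ff(X)\ge n+1 .
\end{equation}
The conjecture holds for surfaces, for tori \cite{CZ83}, for $\C P^n$ \cite{Fo} and for symplectically aspherical manifolds (see \cite{RO}). Holomorphic spheres usually weaken the available estimates \cite{Fl,Sc}. For a monotone toric manifold, Givental \cite{Gi} proved that $\ff(X)$ is at least the minimal Chern number. This gives $2$ instead of $3$ for $S^2\times S^2$, and only $1$ for the blow up of $\C P^2$.

Two negative results are known to us. Buhovsky--Humili\`ere--Seyfaddini \cite{BHS} constructed Hamiltonian \emph{homeomorphisms} with one fixed point whenever $n\ge2$. A recent preprint of OpenAI \cite{OAI} disproves the smooth conjecture by a Hamiltonian diffeomorphism of the quadric threefold with three fixed points. To our knowledge the conjecture has remained open in dimension four and for toric manifolds, and it was not known whether $\ff(X)\ge2$ always holds.

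Our lower bounds use the theorem of Fukaya--Oh--Ohta--Ono \cite{FOOO} that the quantum cohomology of a Fano toric manifold is the Jacobian ring of a potential function over the Novikov field. Each critical point lies over a point $u$ of the moment polytope, and the valuation of the $i$-th divisor class there is the affine distance $\ell_i(u)$ to the $i$-th facet. In \cite{FOOO} this locates non-displaceable Lagrangian fibers. We read $\ell_i(u)$ instead as a rate of exchange between degree and action. It tells how soon a Lusternik--Schnirelmann chain can come back to the same fixed point with a different capping. This gives lower bounds for $\ff(X)$. For the upper bounds, we show that critical points whose values differ by a period need not give different fixed points.

\begin{thm}\label{thm:fano}
Let $X$ be a compact Fano toric manifold of complex dimension $n$, with any torus invariant K\"ahler form. If $X\ne\C P^n$, then $\ff(X)\le n$. Thus Arnold's conjecture holds for $X$ if and only if $X=\C P^n$.
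\end{thm}

In the following cases the bound given by the potential function is the exact answer.

\begin{thm}\label{thm:exact}
Let $n\ge2$.
\begin{enum%
erate}
\item If $X=\C P^{n_1}\times\dots\times\C P^{n_r}$ is monotone, then $\ff(X)=\gcd(n_1+1,\dots,n_r+1)$.
\item Let $X_\epsilon$ be the one point blow up of $\C P^n$ in which a line has area $1$ and a line in the exceptional divisor has area $\epsilon$. Then $\ff(X_\epsilon)\le n-1$ for $\epsilon<1/2$. Equality holds for rational $\epsilon\le1/6$.
\item Let $Z$ be a monotone compact toric manifold and let $X=\C P^k\times Z$, where $k\ge1$ and a line in $\C P^k$ has sufficiently small area. Then $\ff(X)\le k+1$. Equality holds if the periods of $\omega$ form a discrete group.
\end{enumerate}
\end{thm}

\begin{cor}
For every $n\ge2$ there is a monotone compact toric manifold of dimension $2n$ carrying a smooth Hamiltonian diffeomorphism with exactly one fixed point.
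\end{cor}

One may take $X_{1/3}$ for $n=2$, and $\C P^2\times(\C P^1)^{n-2}$ for $n\ge3$. Neither the number of fixed points nor the dimension four can be lowered. The phenomenon also occurs far from the toric case.

\begin{thm}\label{thm:dense}
Let $X$ be a closed connected symplectic manifold of dimension $2n\ge4$. Assume that some spherical class $A$ satisfies $1\le c_1(A)\le n-1$, and that the areas of the spherical classes with $c_1=0$ are dense in $\R$. Then $X$ has a Hamiltonian diffeomorphism with exactly one fixed point.
\end{thm}

For instance, the assumptions hold after we blow up an arbitrary closed symplectic manifold of dimension at least four at three points, with generic small sizes.

\begin{rem}
Several ingredients of the proofs come from earlier work. Joining fixed points by invariant arcs is an idea of \cite{BHS}, where a tree of such arcs is collapsed by a homeomorphism. Correcting the action of an arc by a small spiral is a device of \cite{BO,BHS}. The cone construction which merges critical points of a function goes back to Takens \cite{Ta}. Farber's closed one-forms with at most one zero \cite{Fa} are a finite dimensional analogue of our examples. The Lusternik--Schnirelmann argument of section \ref{sec:lower} follows \cite{Fl,Sc,GG}. What we add is the observation that the arc may be made invariant by sweeping it across a sphere. When the area and the Chern number of the sphere make up for the differences of action and index, the arc can be collapsed in the smooth category.
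\end{rem}

The paper is arranged as follows. Section \ref{sec:toric} collects the facts on toric manifolds that we need. In section \ref{sec:statement} we state the fusion theorem. We apply it to examples in section \ref{sec:exa}, where we obtain Theorem \ref{thm:dense} and the upper bounds of Theorem \ref{thm:exact}, and we prove Theorem \ref{thm:fano} in section \ref{sec:fano}. Section \ref{sec:lower} derives the lower bounds from the potential function. The proof of the fusion theorem uses no holomorphic curves. It is postponed to sections \ref{sec:model} and \ref{sec:proof} and the appendix.

\section{Compact toric manifolds}\label{sec:toric}

\subsection{Edges and balls}
Let $X$ be a compact toric manifold with moment polytope
\[
P=\{u\in\R^n\mid \ell_i(u)=\langle u,v_i\rangle-\lambda_i\ge0\ \text{ for all } i\}.
\]
We normalize so that the sphere over an edge has area equal to the affine length of the edge. (This differs from \cite{FOOO} by a factor $2\pi$.) A \emph{ball of capacity $c$} is a symplectically embedded copy of the closed ball $\{\pi|z|^2\le c\}\subset\C^n$.

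At a vertex $v$ we use as coordinates $u_1,\dots,u_n$ the $n$ functions $\ell_i$ vanishing at $v$. The edge along the $u_i$-axis has some length $a_i$, and it ends on a facet whose affine function has the form
\begin{equation}\label{eq:facet}
a_i-u_i-\sum_{j\ne i}m_{ij}u_j .
\end{equation}
The integers $m_{ij}$ are the degrees of the summands of the normal bundle of the corresponding sphere. So the Chern number of this edge is $d_i=2+\sum_{j\ne i}m_{ij}$. If $X$ is Fano, every edge has positive Chern number. For $c<\min a_i$, the preimage of the corner $\{u_1+\dots+u_n\le c\}$ is a ball of capacity $c$.

\begin{lem}\label{lem:edges}
Suppose $X\ne\C P^n$, and let $a$ be the least length of an edge of $P$.
\begin{enumerate}
\item An edge of length $a$ has Chern number at most $n$.
\item For each $c<a$ there are two disjoint balls of capacity $c$ in $X$.
\item If all edges of length $a$ have Chern number $1$, then $X$ contains a ball of capacity greater than $a$.
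\end{enumerate}
\end{lem}

\begin{proof}
At every vertex, $P$ contains the simplex $\Delta=\{u_i\ge0,\ \sum u_i\le a\}$.

(1) Let $a_1=a$. Evaluating \eqref{eq:facet} at the vertices of $\Delta$ gives $m_{1j}\le1$. If all $m_{1j}$ were $1$, we would have $P=\Delta$ and $X=\C P^n$. Hence $d_1\le n$.

(2) Since $P$ is not a simplex, it has two non-adjacent vertices $v,v'$. In the coordinates at $v$, every vertex other than $v$ satisfies $\sum u_i\ge a$. The corner of size $c$ at $v'$ lies in the convex hull of $v'$ and its neighbors. So it is disjoint from the corner of size $c$ at $v$.

(3) Let $t>0$ be small. By \eqref{eq:facet}, the line through $(t,\dots,t)$ parallel to the $u_i$-axis meets $P$ in a segment of length $a_i+(2-d_i)t$. This is greater than $a$ for every $i$. Therefore $\Int P$ contains $n$ segments of a common length $c'>a$, which pass through one point and are parallel to a lattice basis. The product of their convex hull with $(0,1)^n$ contains balls of every capacity less than $c'$. (This is the distorted diamond embedding of \cite{LMS}. See section 2 \cite{MP} for arbitrary $n$.)
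\end{proof}

\subsection{Potential function}
Let $\Lambda$ be the Novikov field over $\C$ with formal variable $T$, and let $\vv$ be its valuation, $\vv(T^\lambda)=\lambda$. Let $z_i\in H^2(X)$ be the class of the $i$-th toric divisor. Suppose $X$ is Fano. By Theorem 4.5 \cite{FOOO} the potential function at $u\in\Int P$ is
\[
\PO^u(y)=\sum_iT^{\ell_i(u)}y^{v_i}.
\]
By Theorem 6.1 \cite{FOOO}, the assignment $z_i\mapsto T^{\ell_i(u)}y^{v_i}$ is an isomorphism from $QH(X;\Lambda)$ to the Jacobian ring of $\PO^u$. We say that $\PO$ has a \emph{critical point over $u$} if $\PO^u$ has a critical point $y$ with $\vv(y_j)=0$ for all $j$. Evaluation at $y$ is then a $\Lambda$-algebra homomorphism
\begin{equation}\label{eq:char}
\chi:QH(X;\Lambda)\to\Lambda,\qquad \vv(\chi(z_i))=\ell_i(u).
\end{equation}

\section{Fusion of fixed points}\label{sec:statement}

In this section $X$ is any closed connected symplectic manifold of dimension $2n\ge4$. We define $X_H$ by $\omega(X_H,\cdot)=-dH$ and denote its flow by $\phi^t_H$. A \emph{capping} of a fixed point $p$ of $\phi_H^1$ is a disc $D$ bounded by its orbit. The action is
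\[
\CA_H(p,D)=\int_0^1H_t(\phi^t_H(p))\,dt-\int_D\omega .
\]
If $p$ is nondegenerate, $\ind(p,D)$ denotes the Conley--Zehnder index, normalized to agree with the Morse index for $C^2$-small Morse functions. The sign of $\det(1-d\phi^1_H(p))$ is $(-1)^{\ind(p,D)}$. Gluing a sphere of class $-A$ to $D$ has the effect
\begin{equation}\label{eq:recap}
(\CA_H,\ind)\longmapsto(\CA_H+\omega(A),\ \ind+2c_1(A)).
\end{equation}
We call a set of integers of the form $\{2m+1,\dots,2m+2n-1\}$, $m\in\Z$, a \emph{window}. Every integer lies in some window.

\begin{thm}\label{thm:fusion}
Suppose that $\phi=\phi^1_H$ has finitely many fixed points. Let $p_1,\dots,p_k$ be distinct nondegenerate fixed points with cappings $D_1,\dots,D_k$. Assume that the actions $\CA_H(p_j,D_j)$ are all equal and that the indices $\ind(p_j,D_j)$ lie in one window. Then there is a Hamiltonian diffeomorphism $\psi$, generated by a Hamiltonian vanishing near the other fixed points of $\phi$, such that $\Fix(\psi\circ\phi)$ consists of those other fixed points and exactly one more point.
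\end{thm}

We will prove Theorem \ref{thm:fusion} in section \ref{sec:proof}. We use it in the following form.

\begin{defn}
A Morse function $H$ is \emph{slow} if the fixed points of $\phi^1_H$ are exactly its critical points, and the linearized flow at each of them has no eigenvalue $1$ for $0<t\le1$.
\end{defn}

A $C^2$-small Morse function is slow, since a vector field with small Lipschitz constant has no short nonconstant periodic orbits \cite{Yo}. For a slow function, a critical point $p$ with the constant capping has action $H(p)$, and its index is the Morse index $i(p)$.

\begin{cor}\label{cor:fusion}
Let $H$ be slow, and choose a spherical class $A_p$ for each critical point $p$. Suppose that the critical points are divided into $m$ groups so that, within each group, the numbers $H(p)+\omega(A_p)$ are equal and the numbers $i(p)+2c_1(A_p)$ lie in one window. Then $X$ has a Hamiltonian diffeomorphism with exactly $m$ fixed points.
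\end{cor}

\begin{proof}
Use \eqref{eq:recap} and apply Theorem \ref{thm:fusion} to one group after another. The actions and indices of the remaining fixed points do not change.
\end{proof}

\section{Examples}\label{sec:exa}

\begin{exm}[Products]\label{ex:prod}
On $\C P^k$ with lines of area $a$, put
\[
H=\frac a{k+1}\cdot\frac{\sum_jj|\zeta_j|^2}{\sum_j|\zeta_j|^2},
\]
where $\zeta_0,\dots,\zeta_k$ are homogeneous coordinates. The flow multiplies $\zeta_j$ by $e^{2\pi\sqrt{-1}jt/(k+1)}$, so $H$ is slow. The $j$-th coordinate point has index $2j$ and value $ja/(k+1)$.

On a product of projective spaces with $[\omega]=c_1$, the sum of these functions is slow, and a critical point of index $2j$ has value $j$. Let $N=\gcd(n_i+1)$ be the minimal Chern number. By \eqref{eq:recap} we may replace $j$ by its remainder modulo $N$. Corollary \ref{cor:fusion} gives $\ff\le N$, the upper bound in Theorem \ref{thm:exact} (1).

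Next let $Z$ be toric. A generic component of its moment map is a Morse function with only even indices. By Smale's rearrangement theorem, there is such a function $g$ whose value at each critical point is half the index. For small $a$ the function $H+ag/(k+1)$ on $\C P^k\times Z$ is slow, and a critical point of index $2j$ has value $ja/(k+1)$. Using multiples of the line we reduce $j$ modulo $k+1$. This gives the upper bound in Theorem \ref{thm:exact} (3).
\end{exm}

\begin{rem}
No assumption on $\pi_1$ enters Theorem \ref{thm:fusion}. If we allow odd indices, the last construction gives four fixed points on $S^2\times T^{2m}$ when the sphere is small enough. We point this out because \cite{Oh90} is quoted for the lower bound $\max\{k+1,2m+1\}$ on $\C P^k\times T^{2m}$. The term $k+1$ agrees with our results, but the term $2m+1$ cannot be valid for all product forms.
\end{rem}

A second source of examples is the presence of large balls.

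\begin{prop}\label{prop:balls}
Suppose that $X$ has dimension $2n\ge4$ and admits a Morse function with only even indices. Suppose that $X$ contains disjoint balls $B_-,B_+$ of capacities $c_-,c_+$. Let $A$ be a spherical class with $\omega(A)=a>0$ and $c_1(A)=d$.
\begin{enumerate}
\item If $1\le d\le n-1$ and $c_->a$, then $\ff(X)\le n$.
\item If $1\le d\le n-1$ and $c_-,c_+>a$, then $\ff(X)\le n-1$.
\item If $2\le d\le n$ and $c_-+c_+>a$, then $\ff(X)\le n$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a Morse function $g$ with even indices whose value at each critical point is half the index. It has one minimum and one maximum. By the disc theorem, a diffeomorphism of $X$ carries $B_\pm$ to Morse charts at these two points. So we may assume $g=\kappa\pi|z|^2$ on $B_-$ and $g=n-\kappa\pi|z|^2$ on $B_+$, for some $\kappa>0$.

Fix $0<\sigma<1$. Given $0\le h_\pm<\sigma c_\pm$, choose smooth functions $\rho_\pm$ on $[0,c_\pm]$ which vanish near $c_\pm$ and satisfy $\rho_\pm(0)=h_\pm$ and $-\sigma\le\rho'_\pm\le0$. Put
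\[
H=\eta g\pm\rho_\pm(\pi|z|^2)\ \text{ on }B_\pm,\qquad H=\eta g\ \text{ elsewhere.}
\]
For all small $\eta>0$, independently of $h_\pm$, the function $H$ is slow. In fact the balls are invariant, the slope of $H$ as a function of $\pi|z|^2$ has absolute value in $(0,1)$ there, and $\eta g$ is slow. The minimum of $H$ is $-h_-$ and the maximum is $n\eta+h_+$. For $1\le j\le n-1$, the critical points of index $2j$ have value $j\eta$. This makes $n+1$ groups. We take $\sigma$ close to $1$, so that the following choices are allowed.

(1) Let $h_-=a-\eta$ and assign $A$ to the minimum. It acquires value $\eta$ and index $2d\in[2,2n-2]$, so it joins the group of index $2$.

(2) In addition let $h_+=a-(n-1)\eta$ and assign $-A$ to the maximum. It acquires value $\eta$ and index $2n-2d\in[2,2n-2]$, so it joins the same group.

(3) Let $h_-+h_+=a-n\eta$ and assign $A$ to the minimum. It acquires the value of the maximum. The indices $2d$ and $2n$ lie in the window $\{3,\dots,2n+1\}$.

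In each case Corollary \ref{cor:fusion} applies.
\end{proof}

\begin{exm}[Blow up]\label{ex:blow}
The moment polytope of $X_\epsilon$ is $\{u_i\ge0,\ \epsilon\le\sum u_i\le1\}$. For $\epsilon<c<1/2$ the corners $\{u_1\ge1-c\}$ and $\{u_2\ge1-c\}$ give disjoint balls of capacity $c$. A line in the exceptional divisor has area $\epsilon$ and Chern number $n-1$. Proposition \ref{prop:balls} (2) gives the upper bound in Theorem \ref{thm:exact} (2).
\end{exm}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $d=c_1(A)$ and let $H$ be a $C^2$-small Morse function. Put $\nu_p=d$ if $i(p)=0$, $\nu_p=-d$ if $i(p)=2n$, and $\nu_p=0$ otherwise. Then $1\le i(p)+2\nu_p\le2n-1$. The areas of the spherical classes of Chern number $\nu_p$ are dense in $\R$. So we may add to $H$ an arbitrarily $C^2$-small function, constant near each critical point, and obtain $H(p)+\omega(A_p)=0$ for classes $A_p$ with $c_1(A_p)=\nu_p$. Corollary \ref{cor:fusion} applies with one group.
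\end{proof}

\section{Fano toric manifolds}\label{sec:fano}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
The case of $\C P^n$ is Fortune's theorem \cite{Fo}. Let $X\ne\C P^n$, so that $n\ge2$, and let $a$ be the least length of an edge.

Suppose first that some edge of length $a$ has Chern number $d\ge2$. By Lemma \ref{lem:edges} (1) and (2), we have $d\le n$ and there are two disjoint balls of capacity $2a/3$. Proposition \ref{prop:balls} (3) gives $\ff(X)\le n$.

Otherwise every edge of length $a$ has Chern number $1$, since $X$ is Fano. Lemma \ref{lem:edges} (3) provides a ball $B_-$ of capacity greater than $a$. We take a small ball $B_+$ in its complement and apply Proposition \ref{prop:balls} (1).

In both cases \eqref{eq:arnold} fails.
\end{proof}

We do not know whether the Fano assumption can be removed.

\section{Critical points of potential function and lower bounds}\label{sec:lower}

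In this section we assume that the periods of $\omega$ form a discrete group. We use the spectral invariants $c(b,H)$ of nonzero homogeneous classes $b$ in the graded quantum cohomology. They have the following standard properties. (See \cite{Oh05,Us,FOOO19} for their construction on closed symplectic manifolds, and \cite{GG} for the form in which we use them.)
\begin{enumerate}
\item[(S1)] $|c(b,H)-c(b,K)|\le\max|H-K|$, and $c(b,0)=-\vv(b)$. Here $\vv(b)$ is the least valuation of a coefficient of $b$.
\item[(S2)] $c(bb',H\#K)\le c(b,H)+c(b',K)$, where $H\#K$ generates $\phi^t_H\phi^t_K$.
\item[(S3)] $c(b,H)$ is the action of a capped fixed point whose mean index differs from $n-\deg b$ by at most $n$. The mean index changes under recapping in the same way as $\ind$ in \eqref{eq:recap}.
\item[(S4)] If a function $F\le0$ is $C^2$-small and $z\in H^*(X)$ is Poincar\'e dual to a cycle in $\{F<0\}$, then $c(z,F)<0$.
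\end{enumerate}

\begin{prop}\label{prop:lower}
Let $X$ be Fano toric, and suppose that $\PO$ has a critical point over $u$. If $\ff(X)\le m$, where $m\ge1$, then for each $i$ there is a spherical class $A$ with
\[
0<\omega(A)\le m\,\ell_i(u),\qquad |c_1(A)|\le m+n .
\]
\end{prop}

\begin{proof}
Let $\phi^1_H$ have at most $m$ fixed points. Put $z=z_i$ and $s=\ell_i(u)$. By \eqref{eq:char}, no power of $z$ vanishes. Let $c_\alpha=c(z^\alpha,H)$ for $\alpha=0,1,2,\dots$. Since $\chi$ is linear on a finite dimensional space, $\vv(b)\le\vv(\chi(b))+C$ for a constant $C$. So (S1) gives
\begin{equation}\label{eq:slope}
c_\alpha\ge-\alpha s-C'.
\end{equation}

We next show $c_{\alpha+1}<c_\alpha$, following \cite{GG}. Take $F\le0$ whose zero set is a union of small disjoint closed balls centered at the fixed points. For small $\tau\ge0$, the Hamiltonian $H\#\tau F$ has the same fixed points and the same actions as $H$. These actions form a discrete set. Hence $c(z^{\alpha+1},H\#\tau F)=c_{\alpha+1}$ by (S1) and (S3). The class $z$ is dual to a cycle avoiding the balls. So (S2) and (S4) give $c_{\alpha+1}\le c_\alpha+c(z,\tau F)<c_\alpha$.

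The differences $c_\alpha-c_{\alpha+m}$ lie in a closed discrete set. By \eqref{eq:slope}, one of them is at most $ms$. Among the $m+1$ capped fixed points which (S3) attaches to $z^\alpha,\dots,z^{\alpha+m}$, two have the same underlying point. Their cappings differ by a class $A$ with $0<\omega(A)\le ms$. Comparing mean indices we find $2|c_1(A)|\le2m+2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
The upper bounds were proved in section \ref{sec:exa}. We have $\ff\ge1$ by the Lefschetz theorem.

If a toric manifold is monotone, there is a point $u$ at which all the $\ell_i$ have a common value $s$. Then $\PO^u=T^s\sum y^{v_i}$. The sum is a proper function of $\log y\in\R^n$, so it attains a minimum, and $\PO$ has a critical point over $u$.

(1) With $[\omega]=c_1$ we have $s=1$, and every positive period is at least $N$. Proposition \ref{prop:lower} gives $\ff\ge N$. This is Givental's bound.

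(2) Let $n\ge3$, $s=\epsilon/(n-1)$ and $u=(s,\dots,s)$. Then
\[
\PO^u=T^s(y_1+\dots+y_n+y_1\cdots y_n)+T^{1-ns}(y_1\cdots y_n)^{-1},
\]
and $1-ns>s$. The leading term equation has the $n-1$ nondegenerate solutions $y_1=\dots=y_n=\rho$, $\rho^{n-1}=-1$. They lift to critical points over $u$ by Theorem 10.4 \cite{FOOO}. If $\ff\le n-2$, Proposition \ref{prop:lower} gives $A$ with $0<\omega(A)<\epsilon$ and $|c_1(A)|\le2n-2$. Write
\[
\omega(A)=p+q\epsilon,\qquad c_1(A)=(n+1)p+(n-1)q,\qquad p,q\in\Z .
\]
Clearly $p\ne0$. Since $\omega(A)-sc_1(A)=p(1-(n+1)s)$, we obtain
\[
\omega(A)\ge1-(3n-1)s\ge1-5\epsilon\ge\epsilon,
\]
a contradiction.

(3) Scale so that $[\omega_Z]=c_1(Z)$, let $a$ be the area of the line $L$, and put $s=a/(k+1)$. The potential function is the sum of those of the two factors. So it has a critical point over a point with $\ell_i(u)=s$ for some $i$. If $\ff\le k$, we find $A=pL+B$, $B\in H_2(Z)$, with $0<\omega(A)<a$ and $|c_1(A)|\le2n$. The first condition forces $c_1(B)\ne0$. Since $\omega(A)-sc_1(A)=(1-s)c_1(B)$, we get $\omega(A)\ge1-(2n+1)s$. This is impossible for small $a$.
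\end{proof}

\begin{rem}
Thus $\ff$ depends on the K\"ahler class. For rational classes on $\C P^2\times\C P^1$, it equals $3$ when the first factor is small, $2$ when the second factor is small, and $1$ in the monotone case.
\end{rem}

\section{Local models}\label{sec:model}

We now begin the proof of Theorem \ref{thm:fusion}. Fix $k\ge2$ and integers $i_1,\dots,i_k\in[1,2n-1]$. We use symplectic coordinates $(x,y,w)\in\R\times\R\times\R^{2n-2}$, and we identify $\R$ with the $x$-axis.

Let $Q_j(w)=\frac12\sum\pm w_l^2$ have index $i_j-1$. Choose a smooth function $g(x)$ whose zeros are exactly $1,\dots,k$, and a smooth family of quadratic forms $Q^x(w)$, such that
\[
g(x)=(-1)^j(x-j),\qquad Q^x=Q_j
\]
for $x$ near $j$. For $j=1$ we require this also for all $x\le1$, and for $j=k$ for all $x\ge k$. We put
\[
G(x,y,w)=g(x)y+Q^x(w).
\]
The critical points of $G$ are the points $1,\dots,k$ of the axis, and the point $j$ has Morse index $i_j$. The flow is complete, because $\dot x=-g(x)$ and the remaining equations are successively linear. It preserves the axis. For $0<\delta<1$ let $\Phi=\phi^\delta_G$, and let $f$ be the restriction of $\Phi$ to the axis. A fixed point of $\Phi$ must satisfy $g(x)=0$, and so $\Fix\Phi=\{1,\dots,k\}$.

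\begin{lem}\label{lem:cone}
If $\delta$ is small, there is a compact interval $J$ of the axis, containing $[1,k]$ in its interior, with the following property. For every neighborhood $U$ of $J$ there are a compact set $\mathcal K$ with $\mathcal K\cup\Phi^{-1}(\mathcal K)\subset U$, and a diffeomorphism $\Theta$ generated by a Hamiltonian supported in $\mathcal K$, such that $\Theta\circ\Phi$ has exactly one fixed point. This point and the points $1,\dots,k$ lie in $\mathcal K$.
\end{lem}

\begin{proof}
Choose a smooth $\lambda:\R\to[0,1/2]$ which is $0$ on $[0,k+1]$ and $1/2$ outside a compact set. Put $\beta(x)=\lambda(x)(x-1)$ for $x\le1$ and $\beta(x)=\lambda(x)(x-k)$ for $x\ge1$. The vector field
\[
V=\beta(x)\,\partial_x+(1-\lambda(x))\,y\,\partial_y+\tfrac12\,w\cdot\partial_w
\]
satisfies $VG=G$. Let $r$ be the Euclidean norm. There is $R>k$ such that $Vr>0$ for $r\ge R$. We modify $V$ on $\{r<R\}$ so that $Vr>0$ for all $r>0$ and $V=r\partial_r$ near $0$. Its flow identifies $\R^{2n}\setminus\{0\}$ with $\R\times S$, where $S=\{r=R\}$. In these coordinates $G(t,\xi)=e^th(\xi)$ for $t\ge0$. Since $G$ has no critical point on $S$, the function $h$ and its differential have no common zero.

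Choose $F(t)>0$ with $F'>0$, such that $F=e^t$ for $t\ge0$ and $F=\exp(-e^{-t})$ for $t\ll0$. Put $G'=F(t)h(\xi)$ and $G'(0)=0$. Near $0$, both $t-\log r$ and $\xi$ are homogeneous of degree zero. Hence $G'$ is smooth, and flat at $0$. It equals $G$ for $r\ge R$, and $0$ is its only critical point.

For small $\delta$ the only fixed point of $\phi^\delta_{G'}$ is $0$. Indeed, this map equals $\Phi$ outside a compact set independent of $\delta<1$, and on this compact set we apply the lower bound \cite{Yo} for periods. The map $\Theta=\phi^\delta_{G'}\circ\Phi^{-1}$ is generated by a Hamiltonian supported in a closed ball $\mathcal K\supset\{r\le R\}$. Let $J$ contain the projection of $\mathcal K\cup\Phi^{-1}(\mathcal K)$ to the axis.

The map $(x,y,w)\mapsto(x,\varepsilon^2y,\varepsilon w)$ multiplies both $\omega$ and $G$ by $\varepsilon^2$, so it commutes with $\Phi$. We conjugate $\Theta$ by this map and replace $\mathcal K$ by its image. For small $\varepsilon$ the lemma follows.
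\end{proof}

\begin{lem}\label{lem:linear}
Let $p$ be a nondegenerate fixed point of $\phi$, placed at the origin of a Darboux chart. Let $M\in\Sp(2n)$ be such that $\det(1-M)$ is nonzero and has the sign of $\det(1-d\phi(p))$. Then there is a Hamiltonian isotopy $\psi_t$ such that $\psi_1\phi=M$ near $p$, $\Fix(\psi_1\phi)=\Fix\phi$, and $p$ is a nondegenerate fixed point of every $\psi_t\phi$. Its Hamiltonian is supported in a given neighborhood of $p$, and vanishes at $p$ together with its differential.
\end{lem}

In particular the action and the index of $p$, for any capping, are unchanged.

\begin{proof}
The symplectic matrices with a given sign of $\det(1-M)$ form a connected set \cite{CZ84}. Join $d\phi(p)$ to $M$ by a path $M_\tau$ in this set. There is $c>0$ such that the maps $M_\tau$, and $\phi$ near $0$, move each $z$ by at least $c|z|$ and send it to a point of norm at most $|z|/c$. Composing one of them with a map $\theta$ satisfying $|\theta(z)-z|\le c^2|z|/2$ creates no fixed point and keeps $0$ nondegenerate.

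Suppose that a Hamiltonian has vanishing $1$-jet at $0$, and has Hessian bounded by $\eta$ on a ball about $0$. Cut it off by a standard bump function rescaled to this ball. The new Hessian is at most $C\eta$, with $C$ independent of the radius. For small $\eta$, the flow therefore satisfies the above condition on $\theta$.

We apply this first to the isotopy $z\mapsto\theta(tz)/t$ from the identity to $\theta=d\phi(p)\circ\phi^{-1}$, whose Hamiltonian is $O(|z|^3)$. This makes $\phi$ linear near $p$. We then subdivide the path $M_\tau$ finely. Each step is effected by a small quadratic Hamiltonian, which we cut off in a ball so small that the preceding map is linear on its preimage.
\end{proof}

\section{Invariant arcs and proof of the fusion theorem}\label{sec:proof}

We may assume $k\ge2$. Write $\ind(p_j,D_j)=i_j+2m$ with $1\le i_j\le2n-1$, and take $\Phi$, $f$ and $J$ as in section \ref{sec:model}. Put $J^+=J\cup f(J)$. Below, to \emph{modify} $\phi$ means to replace it by $\psi\circ\phi$, and to continue the given Hamiltonian isotopy by the one ending at $\psi$.

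By Lemma \ref{lem:linear} we may assume that there are Darboux charts $\iota_j$, defined near the point $j$ of the axis and sending it to $p_j$, with $\phi\circ\iota_j=\iota_j\circ\Phi$. Their images are small and disjoint. The linear model at $j$ commutes with $(x-j,y,w)\mapsto(\lambda(x-j),y/\lambda,w)$. Composing $\iota_1$ and $\iota_k$ with such maps, we may assume that they are defined, and conjugate $\Phi$ to $\phi$, near $J^+\cap\{x\le1\}$ and near $J^+\cap\{x\ge k\}$ respectively.

\begin{prop}\label{prop:arc}
We can modify $\phi$, by a Hamiltonian vanishing near $\Fix\phi$ and without changing $\Fix\phi$, so that the following holds. There is a symplectic embedding $\iota$ of a neighborhood of $J^+$, agreeing with $\iota_j$ near each $j$, such that $\phi\circ\iota=\iota\circ\Phi$ near $J$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:fusion}]
Apply Lemma \ref{lem:cone} to a neighborhood $U$ of $J$ on which $\phi\circ\iota=\iota\circ\Phi$, and modify $\phi$ by $\iota\Theta\iota^{-1}$. Outside $\iota(\mathcal K)$ the fixed point set does not change. Inside $\iota(\mathcal K)$, the points $p_1,\dots,p_k$ are replaced by the unique fixed point of $\Theta\circ\Phi$.
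\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arc}]
Suppose that $\iota$ has been constructed over $\{x\le j\}$. We extend it over $I=[j,j+1]$. Put
\[
Y=\Fix\phi\ \cup\ \iota(J^+\cap\{x\le j\})\ \cup\ \iota_k(J^+\cap\{x\ge k\}).
\]
All Hamiltonians below vanish near $Y$. So they preserve the actions, the indices and the preceding constructions. We treat the case $f(s)>s$ on $\Int I$. The other case is symmetric.

\smallskip
\noindent\emph{Step 1: Choice of an arc.}
Take $a,b\in\Int I$ close to $j$ and $j+1$ respectively. We choose an embedded arc $\gamma:I\to X$ with $\gamma=\iota_j$ on $[j,a]$ and $\gamma=\iota_{j+1}$ on $[b,j+1]$. On very short intervals just after $a$ and just before $b$, we require that $\gamma(s)=(s,e(s))$ in the respective charts, where $e(s)\in\R^{2n-1}$ is nonzero. Elsewhere $\gamma$ is generic. Put
\[
\gamma_0=\phi\circ\gamma,\qquad\gamma_1=\gamma\circ f,\qquad K=[f^{-1}(a),b].
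\]
Then $\gamma_0=\gamma_1$ outside $\Int K$. Moreover $\gamma_0(\Int I)$ and $\gamma_1(\Int I)$ avoid $Y$, and
\begin{equation}\label{eq:gen}
\gamma_0(\Int K)\cap\gamma_1(\Int K)=\emptyset,\qquad\phi(\gamma_0(s))\ne\gamma_1(s)\quad(s\in K).
\end{equation}
On the prescribed parts of $\gamma$ these properties are read off from the linear model. On the rest they follow from general position. Since $\phi(\gamma_1(s))=\gamma_0(f(s))\ne\gamma_0(s)$, and the open arcs contain no fixed point, we obtain
\begin{equation}\label{eq:bdry}
\phi(\gamma_\alpha(s))\ne\gamma_\beta(s)\qquad(s\in\Int I,\ \alpha,\beta\in\{0,1\}).
\end{equation}
Our aim is to move $\gamma_0$ to $\gamma_1$.

\smallskip
\noindent\emph{Step 2: Choice of a homotopy.}
The orbits of $p_j$ and $p_{j+1}$ are contractible. Hence there is a homotopy $\Gamma:I\times[0,1]\to X$ from $\gamma_0$ to $\gamma_1$ which is stationary outside $K$. For $s\in I$ consider the loop obtained by following $\phi^t_H(\gamma(s))$, then $\Gamma(s,t)$, and then $\gamma$ from $f(s)$ back to $s$. These loops form a cylinder $\mathcal C$ from the orbit of $p_j$ to that of $p_{j+1}$. By adding a sphere to $\Gamma$ we arrange that
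\begin{equation}\label{eq:class}
D_j\cup\mathcal C\ \text{ is homologous to }\ D_{j+1}.
\end{equation}
The first part of $\mathcal C$ has area $\int H_t(\phi^t_H(p_{j+1}))\,dt-\int H_t(\phi^t_H(p_j))\,dt$, and the third has area zero. So the equality of the actions gives
\begin{equation}\label{eq:area}
\int\Gamma^*\omega=0 .
\end{equation}

Let $R_s=\Gamma(\{s\}\times[0,1])$. We claim that $\Gamma$ can be chosen in its homotopy class so that
\begin{equation}\label{eq:rulings}
R_s\cap Y=\emptyset,\qquad R_s\cap R_{s'}=\emptyset,\qquad\phi(R_s)\cap R_s=\emptyset
\end{equation}
for all $s\ne s'$ in $\Int I$.

Near the ends of $K$, the points $\gamma_0(s)$ and $\gamma_1(s)$ have the same $x$-coordinate $f(s)$. There we let $\Gamma$ be the linear interpolation. Put $O=\Int K\times(0,1)$ and $E=\gamma_0(I)\cup\gamma_1(I)$. Since $2n\ge4$, a generic extension is an immersion on $\Int K\times[0,1]$, the set $\Gamma(O)$ avoids $E\cup Y$, and there are only finitely many double points. Their preimages lie in $O$. We compose $\Gamma$ with a compactly supported diffeomorphism of $O$ so that all these preimages lie on a single segment $\{s\}\times(0,1)$. The first two conditions in \eqref{eq:rulings} now hold.

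They still hold for $h\circ\Gamma$, where $h$ is a diffeomorphism of $X$ close to the identity and supported away from $E\cup Y$. Consider the equation
\[
\phi(h\Gamma(s,t))=h\Gamma(s,t'),\qquad(s,t,t')\in K\times[0,1]^2 .
\]
It has no solution for which the points $\Gamma(s,t)$ and $\Gamma(s,t')$ are close to each other, since they stay away from $\Fix\phi$. By \eqref{eq:bdry} it has none for which both are close to $E$. In the remaining cases, we can vary $h$ at one of the two points independently of the other. There are three unknowns and $2n\ge4$ equations, so there is no solution for generic $h$. This proves the claim.

\smallskip
\noindent\emph{Step 3: Making the arc invariant.}
Cover $K$ by a chain of open intervals $I_1,\dots,I_r$ with closures in $\Int I$, such that consecutive intervals overlap and the others have disjoint closures. Take them sufficiently short. By \eqref{eq:rulings} and compactness, the strips $\Gamma(\overline{I_l}\times[0,1])$ have open neighborhoods $U_l\subset X\setminus Y$ such that
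\begin{equation}\label{eq:tubes}
U_l\cap U_{l'}=\emptyset\ \text{ if }|l-l'|\ge2,\qquad\phi(U_l)\cap U_{l'}=\emptyset\ \text{ if }|l-l'|\le1 .
\end{equation}
Choose a smooth function $\tau:I\to[0,1]$ which is supported in the union of the odd intervals, and equals $1$ on $K$ outside a compact subset of the union of the even intervals. Then $\gamma_{1/2}(s)=\Gamma(s,\tau(s))$ is an embedded arc. The homotopy $\Gamma$ splits into a homotopy from $\gamma_0$ to $\gamma_{1/2}$ over the odd intervals, followed by one from $\gamma_{1/2}$ to $\gamma_1$ over the even intervals. The part over $I_l$ takes place in $U_l$. Let $b_l$ be its area. By \eqref{eq:area}, $\sum b_l=0$.

Using Lemma \ref{lem:spiral}, we deform $\gamma_{1/2}$ over $I_l\cap I_{l+1}$ and within $U_l\cap U_{l+1}$. This adds any prescribed number to $b_l$ and subtracts it from $b_{l+1}$. Doing so for $l=1,\dots,r-1$ we make every $b_l$ zero.

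Lemma \ref{lem:flux} now gives Hamiltonian diffeomorphisms $\psi_{\rm odd}$ and $\psi_{\rm even}$, supported in the union of the odd and of the even $U_l$ respectively, such that $\psi_{\rm odd}\gamma_0=\gamma_{1/2}$ and $\psi_{\rm even}\gamma_{1/2}=\gamma_1$. Put $\psi=\psi_{\rm even}\psi_{\rm odd}$. By the first half of \eqref{eq:tubes}, if $\psi(q)\ne q$ then $q\in U_{l'}$ and $\psi(q)\in U_l$ with $|l-l'|\le1$. So a fixed point $p$ of $\psi\phi$ with $\phi(p)\ne p$ would satisfy $p\in U_l$ and $\phi(p)\in U_{l'}$. This contradicts the second half of \eqref{eq:tubes}. Hence $\Fix(\psi\phi)=\Fix\phi$.

We modify $\phi$ by $\psi$. We now have $\phi\circ\gamma=\gamma\circ f$. Up to homotopy, the cylinder $\mathcal C$ consists of the loops which follow the new isotopy from $\gamma(s)$ to $\gamma(f(s))$ and return along $\gamma$.

\smallskip
\noindent\emph{Step 4: The derivative along the arc.}
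By the isotropic neighborhood theorem and the connectedness of $\Sp(2n-2)$, we can extend $\iota$ over $I$ so that it equals $\gamma$ on $I$ and $\iota_{j+1}$ near $j+1$. Put
\[
\widehat\phi=\iota^{-1}\phi\,\iota,\qquad\theta=\Phi\circ\widehat\phi^{-1}.
\]
Then $\theta$ is a germ of symplectomorphism along $I$, which fixes $I$ pointwise and is the identity near $\partial I$. Its derivative along $I$ is a based loop in the stabilizer $\mathcal S\subset\Sp(2n)$ of the vector $\partial_x$. We claim that this loop is contractible.

Choose a symplectic trivialization of $TX$ over $\mathcal C$ which is given by $d\iota$ on the return paths along $\gamma$, and which extends over $D_j$. By \eqref{eq:class} it extends over $D_{j+1}$ as well. In this trivialization the linearized isotopy lifts the path $s\mapsto d\widehat\phi(s)$ continuously to the universal cover of $\Sp(2n)$. The linearized flow of $G$ lifts $s\mapsto d\Phi(s)$ in the same way. At $s=j$ the two matrices coincide, and their lifts have indices $\ind(p_j,D_j)$ and $i_j$. At $s=j+1$ the indices are $\ind(p_{j+1},D_{j+1})$ and $i_{j+1}$. The difference is $2m$ at both ends. So the two lifts differ by the same deck transformation at both ends, and $d\theta$ is contractible in $\Sp(2n)$.

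The group $\mathcal S$ retracts onto $\Sp(2n-2)$. Since $n\ge2$, the map $\pi_1(\mathcal S)\to\pi_1(\Sp(2n))$ is an isomorphism. The claim follows.

\smallskip
\noindent\emph{Step 5: The germ along the arc.}
Let $M_t(x)$ be a homotopy of loops in $\mathcal S$ from the identity to $d\theta(x)$, equal to the identity for $x$ near $\partial I$. Writing $v=(y,w)$, we put
\[
\theta_t(x,v)=(x,0)+M_t(x)(0,v)+t\bigl(\theta(x,v)-(x,0)-M_1(x)(0,v)\bigr).
\]
These germs join the identity to $\theta$, fix $I$ pointwise, and are symplectic at the points of $I$. We make them symplectic by Moser's argument, using the radial homotopy in $v$. This changes nothing on $I$, near $\partial I$, or for $t=0,1$.

The isotopy $\theta_t$ is then generated by a Hamiltonian $F_t=O(|v|^2)$, which vanishes unless $x$ lies in a compact interval $I'\subset\Int I$. Multiply $F_t$ by a cutoff function of $|v|/\varepsilon$. The resulting vector field is $O(\varepsilon)$. Its time one map $\theta'$ equals $\theta$ near $I$, is supported within distance $\varepsilon$ of $I'$, and moves points by $O(\varepsilon)$. Near $\gamma(I')$ the displacement of $\phi^{-1}$ has a positive lower bound. So for small $\varepsilon$, modifying $\phi$ by $\iota\theta'\iota^{-1}$ creates no fixed point.

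After this modification, $\phi\circ\iota=\iota\circ\Phi$ holds near $I$. This completes the induction and the proof of Proposition \ref{prop:arc}.
\end{proof}

\section{Appendix: Hamiltonian isotopies of arcs}

The two lemmas below are well known (compare \cite{BO,BHS}). We prove them in the form in which we used them. We assume $\dim X\ge4$.

\begin{lem}\label{lem:spiral}
Let $c:I\to X$ be an embedded arc and $s_0\in\Int I$. Let $b:[0,1]\to\R$ be a smooth function vanishing near $0$. There is an isotopy of embedded arcs starting at $c$, which takes place in a given neighborhood of $c(s_0)$ and sweeps out area $b(t)$ up to time $t$. If $b$ vanishes near $1$, we may assume that the isotopy ends at $c$.
\end{lem}

\begin{proof}
Take a small Darboux box, with coordinates $(x_1,y_1,\dots,x_n,y_n)$, which the arc meets exactly in a segment of the $x_1$-axis. Let $\beta\ne0$ be a bump function supported in the interior of this segment. We replace the segment by the graph
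\[
x_2=\mu(t)\beta(x_1)\cos Nx_1,\qquad y_2=\nu(t)\beta(x_1)\sin Nx_1 .
\]
The integral of $x_2\,dy_2$ over it is $\frac N2\mu(t)\nu(t)\int\beta^2$. Choose $\mu$ small and equal to a positive constant near the support of $b$. We require $\mu(0)=0$, and also $\mu(1)=0$ in the last case of the lemma. The area condition is met by taking $\nu$ to be a constant multiple of $b$. For large $N$ the function $\nu$ is small, and the graph stays in the box.
\end{proof}

\begin{lem}\label{lem:flux}
Let $I_l\subset\Int I$ be finitely many disjoint open intervals and $U_l\subset X$ disjoint open sets. Suppose that two embedded arcs $c_0,c_1:I\to X$ are joined by a homotopy which is stationary outside a compact subset of $\bigcup I_l$. Suppose that its part over each $I_l$ lies in $U_l$ and has area zero. Then there is a Hamiltonian with compact support in $\bigcup U_l$ whose flow $\psi_t$ satisfies $\psi_1\circ c_0=c_1$, and such that $\psi_t\circ c_0$ is homotopic to the given homotopy relative to the boundary.
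\end{lem}

\begin{proof}
Since $\dim X\ge4$, we may assume by general position that the homotopy $c_t$ consists of embedded arcs. We may also assume that it is stationary for $t$ near $0$ and $1$. Choose in each $I_l$ a point near which the homotopy is stationary. A small box about its image meets the arcs $c_t$ only in their stationary part. Applying Lemma \ref{lem:spiral} in these boxes, we arrange that the area swept over each $I_l$ up to time $t$ is zero for all $t$. Then
\[
h_t(s)=\int_{\min I}^s\omega(\partial_sc_t,\partial_tc_t)\,ds
\]
vanishes outside a compact subset of $\bigcup I_l$. The conditions $F_t\circ c_t=h_t$ and $dF_t=-\omega(\partial_tc_t,\cdot)$ along $c_t$ are compatible. We extend them to a function $F_t$ which is affine on the fibers of a tubular neighborhood of $c_t$, and we cut it off in the fiber direction so that its support lies in $\bigcup U_l$. The flow of $F_t$ carries $c_0$ to $c_t$.
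\end{proof}

\end{document}
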